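\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Haus}{\mathcal H}
\newcommand{\la}{\lambda}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}

\begin{document}
\title[A phase transition at dimension $1/4$]{A phase transition at dimension $1/4$ for conditional measures of determinantal point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study determinantal point processes with the integrable kernels $\sin(\theta(x)-\theta(y))/\pi(x-y)$, where the phase $\theta$ may have a Cantor set of singularities. If this set has zero $1/4$-dimensional Hausdorff measure, the process is rigid and its conditional measures are orthogonal polynomial ensembles. If $\theta$ is the Cauchy transform of a regular measure of dimension $s\in(0,1)$, the process is rigid if and only if $s\le 1/4$, while the variance criterion of Ghosh and Peres fails for every $s$. The same threshold decides whether the size of a Haar unitary matrix can be read from its eigenvalues away from a fractal set. The proofs use the subadditivity of conditional variance and a multiplicative chaos generated by half a unit of charge.
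\end{abstract}
\maketitle

\section{Formulation of the main results.}

\subsection{Conditional measures and rigidity.}
Let $U$ be an open subset of the line or of the unit circle, and let $\Conf(U)$ be the space of locally finite configurations on $U$. The number of particles of $X$ in a set $B$ is denoted $\#_B(X)$. For a point process $\Prob$, we write $\Prob(\cdot|X;C)$ for the conditional law of the particles outside $C$, given $X\cap C$.

{\bf Definition} (Ghosh and Peres \cite{GP}). The process $\Prob$ is {\it rigid} if, for every compact $B\subset U$, the number $\#_B(X)$ is almost surely a function of $X\setminus B$.

An {\it orthogonal polynomial ensemble} on an interval or an arc $I$ is a probability measure on $l$-point subsets of $I$ of the form
\begin{equation}\label{ope}
Z^{-1}\prod_{1\le i<j\le l}|t_i-t_j|^2\prod_{i=1}^l\rho(t_i)\,dt_i,\qquad \rho\ge0.
\end{equation}

Consider a smooth projection kernel of the integrable form
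$$
\Pi(x,y)=\frac{A(x)B(y)-B(x)A(y)}{x-y}
$$
with $\int\Pi(x,x)(1+x^2)^{-1}dx<\infty$. Bufetov \cite{Buf} proved that if the determinantal process $\Prob_\Pi$ is rigid, then its conditional measures in compact intervals have the form \eqref{ope}. In the examples, rigidity is verified by the criterion of Ghosh and Peres: one finds compactly supported functions $f$, equal to $1$ on $B$, for which $\sum_{x\in X}f(x)$ has arbitrarily small variance. This works for the sine kernel \cite{Gh}, for the Airy and Bessel kernels \cite{Buf-rigid}, and for de Branges spaces of entire functions \cite{BS}. Its stationary version is studied in \cite{BDQ,LR}.

Ghosh and Krishnapur \cite{GK} posed the problem of reading rigidity from the kernel and showed that the kernel must be a projection. This is not sufficient, as the Bergman kernel of the disc shows \cite{HS}.

Informally, our results say the following. Integrability does not imply rigidity, and among integrable kernels the variance criterion is not necessary for rigidity. The deciding quantity is the Hausdorff dimension of the set where the particles accumulate, and its critical value is $1/4$. Below, $\Haus^s$ is the Hausdorff measure and $\dim$ is the Hausdorff dimension.

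\subsection{Sine kernels with a singular phase.}
Let $0<s<1$. A positive measure $m$ with compact support $\sigma\subset\R$ is {\it $s$-regular} if
$$
C^{-1}r^s\le m([t-r,t+r])\le Cr^s,\qquad t\in\sigma,\ 0<r\le1.
$$
On $U=\R\setminus\sigma$ set
$$
\theta(x)=\int\frac{dm(t)}{t-x},\qquad \Pi_m(x,y)=\frac{\sin(\theta(x)-\theta(y))}{\pi(x-y)}.
$$
This kernel is smooth and integrable and defines an orthogonal projection in $L_2(U)$. Let $\Prob_m$ be the corresponding determinantal process. The sine process, with $\theta(x)=\pi x$, corresponds to a point mass at infinity.

\begin{theorem}\label{main}
Let $m$ be $s$-regular, $0<s<1$.

1. The process $\Prob_m$ is rigid if and only if $s\le1/4$.

2. If $s\le1/4$, then for every compact interval $I\subset U$ the conditional measure $\Prob_m(\cdot|X;U\setminus I)$ is almost surely an orthogonal polynomial ensemble. If $s>1/4$, there is a compact interval $I\subset U$ for which $\#_I$ is not a function of $X\setminus I$.

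3. For every $s$ there is $c>0$ such that all bounded real Borel functions $f$ with compact support in $U$ satisfy
$$
\Var\sum_{x\in X}f(x)\ge c\int\frac{f(x)^2\,dx}{1+x^2}.
$$
\end{theorem}

For instance, take the natural measure on the Cantor set in which each interval is replaced by its two end pieces of relative length $a<1/2$. The process is rigid exactly when $a\le1/16$. By Claim 3, no linear statistic detects this rigidity.

\subsection{Model spaces.}
The general result is most easily stated on the unit circle $\T$, with normalized Lebesgue measure $dx$. Let $H^2\subset L_2(\T)$ be the Hardy space and $H^2_-$ its orthogonal complement. Let $\Theta$ be a nonconstant inner function in the disc $\D$. Its {\it singular set} $\sigma=\sigma(\Theta)$ consists of the points of $\T$ across which $\Theta$ has no analytic continuation. Put $U=\T\setminus\sigma$.

\begin{assumption}\label{null}
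The set $\sigma(\Theta)$ has Lebesgue measure zero.
\end{assumption}

The model space $K_\Theta=H^2\cap\Theta H^2_-$ is then a subspace of $L_2(U)$. The projection onto it has the smooth integrable kernel
$$
\Pi_\Theta(x,y)=\frac{1-\Theta(x)\overline{\Theta(y)}}{1-x\bar y},
$$
which induces a determinantal process $\Prob_\Theta$ on $U$. We write $x\Theta$ for the product of $\Theta$ and the coordinate function. Set
$$
M_\Theta(t)=\int_0^1\frac{|\Theta(\xi t)|}{1-\xi}\,d\xi,\qquad
\sigma_0(\Theta)=\{t\in\T: M_\Theta(t)<\infty\}\subset\sigma(\Theta).
$$

\begin{theorem}\label{model}
Let $\Theta$ satisfy Assumption \ref{null}.

1. Suppose that $\Haus^{1/4}(\sigma)=0$, or that $\Haus^{1/4}(\sigma)<\infty$ and $M_\Theta$ is bounded on $\sigma$. Then $\Prob_\Theta$ is rigid, and for every compact arc $I\subset U$ the measure $\Prob_\Theta(\cdot|X;U\setminus I)$ is almost surely an orthogonal polynomial ensemble.

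2. Suppose that $\dim\sigma_0(\Theta)>1/4$. Then $\Prob_\Theta$ and $\Prob_{x\Theta}$ are not mutually singular, and $\Prob_\Theta$ is not rigid. More precisely, any countable family of compact arcs in $U$ covering almost all of $U$ contains an arc $I$ for which $\#_I$ is not a function of $X\setminus I$.

3. Suppose that $\dim\sigma_0(\Theta)>0$. Then there is $c>0$ such that $\Var\sum_{x\in X}f(x)\ge c\int f^2dx$ for all bounded real Borel $f$ with compact support in $U$.
\end{theorem}

\begin{corollary}\label{sets}
Let $\sigma\subset\T$ be a compact set of upper box dimension less than $1$. If $\dim\sigma<1/4$, then $\Prob_\Theta$ is rigid for every $\Theta$ with singular set $\sigma$. If $\dim\sigma>1/4$, then $\Prob_\Theta$ is not rigid for some $\Theta$ with singular set $\sigma$.
\end{corollary}

{\bf Remark.} Claim 1 of Theorem \ref{model} needs no growth condition on the diagonal of the kernel; the condition of \cite{Buf} fails for all the kernels $\Pi_m$. On the other hand, our weight $\rho$ is obtained by a passage to the limit, and we do not have a product formula for it like the one in \cite{Buf}. The theorem also leaves open the case in which $\sigma$ is large but $\sigma_0(\Theta)$ is small.

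\subsection{The circular unitary ensemble.}
The exponent $1/4$ is already visible in classical random matrices. Let $\sigma\subset\T$ be compact. Take Haar unitary matrices of sizes $N$ and $N+1$, and keep only the eigenvalues at distance at least $\varepsilon$ from $\sigma$. Let $d_N(\varepsilon)$ be the total variation distance between the two resulting point processes.

\begin{theorem}\label{cue}
If $\Haus^{1/4}(\sigma)<\infty$, then $\lim\limits_{\varepsilon\to0}\liminf\limits_{N\to\infty}d_N(\varepsilon)=1$. If $\dim\sigma>1/4$, then $\sup\limits_{\varepsilon>0}\limsup\limits_{N\to\infty}d_N(\varepsilon)<1$.
\end{theorem}

\subsection{The method.}
At distance $r$ from the circle, the logarithmic potential of the configuration has variance at most about $\frac12\log(1/r)$. One particle hidden in an arc of length $r$ shifts this potential by $\log(1/r)$. Rounding to the nearest integer therefore miscounts the particles with probability $O(r^{1/4})$. In Section 3 we show that such errors add up over the arcs of a covering of $\sigma$. This subadditivity holds for all determinantal processes with finite rank projection kernels. It follows from the martingale property of conditional kernels, found by Benjamini, Lyons, Peres and Schramm \cite{BLPS} and Lyons \cite{Ly} in the discrete case and by Bufetov, Qiu and Shamov \cite{BQS} in general.

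For the converse, proved in Section 4, we remove half a unit of charge from $\Prob_{x\Theta}$ and add half a unit to $\Prob_\Theta$, in both cases at a random point of $\sigma$. The two resulting processes agree on $U$. Their densities are multiplicative chaos integrals, which stay uniformly integrable above dimension $1/4$.

Averaging over the ways of sending a defect to infinity is the idea by which Peres and Sly \cite{PS} found a rigidity transition for perturbed lattices. Our estimate of the chaos follows the truncation argument of Berestycki \cite{Ber}. Multiplicative chaos for unitary matrices is treated in \cite{NSW}, and Bufetov \cite{Buf-excess} used it, together with the Borodin--Okounkov formula, to find the excess of the sine process. A different proof of rigidity without variance estimates, for stationary log-gases, is given in \cite{DHLM}.

\section{Multiplicative functionals for finite Blaschke products.}

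\subsection{Approximation.}
For a finite-dimensional subspace $V\subset L_2(\T)$, let $\Prob_V$ be the determinantal process of the projection onto $V$. If $h$ and $1/h$ are bounded, then $\Prob_{hV}$ is proportional to $\prod_{x\in X}|h(x)|^2\,\Prob_V$.

We use the stochastic domination theorem of Lyons and Goldman (\cite{Ly}, \cite{Go}, \cite[Section 3]{Ly-ICM}): if $V\subset V'$, then $\Prob_V$ and $\Prob_{V'}$ admit a coupling with $X\subset X'$. If $V'=V\oplus\mathbb C\psi$ and $\|\psi\|=1$, a comparison of cardinalities and intensities gives
\begin{equation}\label{coupling}
X'=X\cup\{y\},\qquad y\text{ has law }|\psi(x)|^2dx.
\end{equation}

Let $d_A(\Prob,\Prob')\in[0,1]$ be the total variation distance between the laws of $X\cap A$ under $\Prob$ and $\Prob'$.

\begin{lemma}\label{approx}
Under Assumption \ref{null}, there are finite Blaschke products $\Theta_N$ converging to $\Theta$ locally uniformly in $\D$ such that, for every compact $A\subset U$,
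$$
d_A(\Prob_{\Theta_N},\Prob_\Theta)\to0,\qquad d_A(\Prob_{x\Theta_N},\Prob_{x\Theta})\to0.
$$
\end{lemma}

{\bf Proof.} By Frostman's theorem \cite[Chapter II]{Ga}, $(\Theta-\alpha)/(1-\bar\alpha\Theta)$ is a Blaschke product for a set of $\alpha$ accumulating at $0$. Choose a complex neighbourhood of $A$, symmetric with respect to $\T$, in which $\Theta$ is holomorphic and $1/2<|\Theta|<2$. For small $\alpha$ the product has no zeros or poles there, so its partial products converge locally uniformly in this neighbourhood and in $\D$. A diagonal argument gives $\Theta_N$ converging to $\Theta$ locally uniformly in $\D$ and near every compact subset of $U$.

The kernels then converge uniformly on $A\times A$. Hence the correlation functions converge, and by Hadamard's inequality the $k$-th one is at most $C^k$. The inclusion-exclusion series for the Janossy densities now gives convergence in total variation. \qed

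Let $E\subset\T$ be compact. We call a sequence $(\Theta_N)$ of finite Blaschke products {\it thick on $E$} if it converges locally uniformly in $\D$ to a function $\Theta_\infty$ with $\sup_EM_{\Theta_\infty}<\infty$. The limit may be zero; thus $\Theta_N=x^N$ is thick on $\T$.

\begin{lemma}\label{thick}
Let $(\Theta_N)$ be thick on $E$. Then $\Theta_\infty(\la t)\to0$ as $\la\to1$, for every $t\in E$. Moreover, there are $\kappa<1$ and $M<\infty$ such that, for every $\la<1$, all sufficiently large $N$ and all $t\in E$, the function $\Theta=\Theta_N$ satisfies
\begin{equation}\label{small}
\max_{0\le\xi\le\la}|\Theta(\xi t)|\le\kappa,\qquad\int_0^\la\frac{|\Theta(\xi t)|}{1-\xi}\,d\xi\le M.
\end{equation}
\end{lemma}

{\bf Proof.} By the Schwarz--Pick lemma, $\tau\mapsto\Theta_\infty(t\tanh\tau)$ is a Lipschitz map from $[0,\infty)$ to the hyperbolic disc, with an absolute constant. The integral of its modulus is at most $M_{\Theta_\infty}(t)$. So it tends to $0$, and its hyperbolic distance from $0$ is bounded in terms of $M_{\Theta_\infty}(t)$. Uniform convergence on the disc of radius $\la$ gives \eqref{small}. \qed

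\subsection{The Borodin--Okounkov formula.}
In the rest of this section, $\Theta$ is a finite Blaschke product with zeros $a_1,\dots,a_N$, and $\E$ is the expectation under $\Prob_\Theta$. With $q(x)=\prod(1-\bar a_jx)$ we have $K_\Theta=\{p/q:\deg p<N\}$. Thus $\Prob_\Theta$ is the ensemble \eqref{ope} on $\T$ with weight $|q|^{-2}$.

For a real Lipschitz function $f$ on $\T$ put
$$
S_f=\sum_{x\in X}f(x)-\E\sum_{x\in X}f(x),
$$
$$
\|f\|_*^2=\sum_{k\in\mathbb Z}|k||\hat f(k)|^2=\iint\frac{|f(x)-f(y)|^2}{|x-y|^2}\,dx\,dy.
$$
Let $\langle\cdot,\cdot\rangle_*$ be the corresponding bilinear form. Let $f_+$ and $f_-$ be the parts of $f$ with positive and with negative frequencies. For $z\in\D$, we write $f(z)$ for the harmonic extension of $f$. The Hankel operator $\Gamma[b]:H^2\to H^2_-$ is multiplication by $b$ followed by orthogonal projection onto $H^2_-$; its matrix is $(\hat b(-i-j-1))_{i,j\ge0}$.

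Define $\varphi_z(x)=\log|x-z|=\log|1-\bar zx|$ for $z\in\D$, $x\in\T$. The Fourier series of $\varphi_z$ gives
\begin{equation}\label{cov}
\langle f,\varphi_z\rangle_*=\tfrac12\bigl(f(0)-f(z)\bigr),\qquad
\langle\varphi_z,\varphi_w\rangle_*=-\tfrac12\log|1-\bar zw|.
\end{equation}

The next identity is due to B\"ottcher \cite{Bo}. We recall how it follows from the classical one.

\begin{lemma}\label{BO}
With $\Gamma=\Gamma[\Theta e^{f_+-f_-}]$ we have
\begin{equation}\label{subgauss}
\E e^{S_f}=e^{\|f\|_*^2/2}\det(1-\Gamma^*\Gamma)\le e^{\|f\|_*^2/2}.
\end{equation}
\end{lemma}

{\bf Proof.} The formula of Geronimo--Case and Borodin--Okounkov \cite{GC,BO} states that, for real Lipschitz $h$, the $N\times N$ Toeplitz determinant with symbol $e^h$ is
$$
D_N(e^h)=\exp\bigl(N\hat h(0)+\tfrac12\|h\|_*^2\bigr)\det(1-G^*G),\qquad G=\Gamma[x^Ne^{h_+-h_-}].
$$
Take $g=-\log|q|^2=-2\sum\varphi_{a_j}$. Then $x^Ne^{g_+-g_-}$ is a unimodular constant times $\Theta$, and $\Gamma[\Theta]=0$. The expectation of $\prod e^{f(x)}$ is $D_N(e^{f+g})/D_N(e^g)$. By \eqref{cov},
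$$
N\hat f(0)+\langle f,g\rangle_*=\sum_jf(a_j)=\E\sum_{x\in X}f(x),
$$
and the identity follows. The symbol of $\Gamma$ is unimodular, so $\|\Gamma\|\le1$ and the determinant lies in $[0,1]$. \qed

\subsection{The logarithmic potential.}
Write $S_z=S_{\varphi_z}$ and
$$
k_z(x)=\frac{\sqrt{1-|z|^2}}{1-\bar zx},\qquad
\beta_z(x)=\Bigl(\frac{1-\bar zx}{1-z\bar x}\Bigr)^{1/2}.
$$
Powers of $1-\bar zx$ and $1-z\bar x$ are principal. For $f=u\varphi_z$, the operator in Lemma \ref{BO} is $\Gamma_u=\Gamma[\Theta\beta_z^u]$. For $z=\la t$ with $t\in\T$, set
$$
\epsilon_\Theta(z)=\int_0^{\la/(1-\la)}\bigl|\Theta\bigl((\la-(1-\la)y)t\bigr)\bigr|\,\frac{1+y^{-1/2}}{(1+y)^{3/2}}\,dy.
$$

\begin{lemma}\label{field}
Let $z=\la t$, and let $\Theta$ satisfy \eqref{small}.

1. We have $\|\Gamma_u\|\le\kappa$ for $|u|\le5/4$.

2. The function $u\mapsto\log\E e^{uS_z}-u^2\|\varphi_z\|_*^2/2$ vanishes at $0$ and is Lipschitz on $[-5/4,5/4]$, with a constant depending only on $\kappa$ and $M$.

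3. We have $\|\Gamma_1k_z\|\le C\epsilon_\Theta(z)$ with an absolute constant $C$.
\end{lemma}

{\bf Proof.} By rotation we may take $t=1$. The symbol
$$
\Theta(x)(1-\la x)^{u/2}(1-\la/x)^{-u/2}
$$
continues analytically to $\D\setminus[0,\la]$. In the integral giving its negative Fourier coefficients, collapse the contour onto the cut. With $e_\xi=(\xi^j)_{j\ge0}$, this gives the matrix identity
\begin{equation}\label{cut}
\Gamma_u=\frac{\sin(\pi u/2)}{\pi}\int_0^\la\Theta(\xi)W(\xi)^{u/2}\,e_\xi e_\xi^{\top}\,d\xi,\qquad
W(\xi)=\frac{\xi(1-\la\xi)}{\la-\xi}.
\end{equation}
If $\Theta$ is replaced by $1$, the right side is, up to sign, a positive matrix. Its norm is at most $1$, because it is a Hankel matrix with unimodular symbol. Claim 1 now follows from the Cauchy--Schwarz inequality.

Put $y=(\la-\xi)/(1-\la)$. Then $1-\xi=(1-\la)(1+y)$ and $\xi\le W(\xi)\le1+2/y$. Since $\|e_\xi\|^2\le(1-\xi)^{-1}$, for $|u|\le5/4$ the trace norm of $\partial_u\Gamma_u$ is at most
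$$
C\int_0^\la|\Theta|\,\frac{W^{3/4}+W^{-3/4}}{1-\xi}\,d\xi
\le C\int_0^\la|\Theta|\,\frac{1+\xi^{-3/4}+y^{-3/4}}{1-\xi}\,d\xi\le C'(1+M).
$$
By Claim 1, the derivative of $\log\det(1-\Gamma_u^*\Gamma_u)$ is bounded in absolute value by $2C'(1+M)/(1-\kappa^2)$. This proves Claim 2.

Finally, $\Gamma_1k_z$ is obtained from \eqref{cut} by replacing $e_\xi^\top$ with the number $k_z(\xi)$, and $k_z(\xi)\le\sqrt{2(1-\la)}/(1-\xi)$. Hence
$$
\|\Gamma_1k_z\|\le C\int_0^\la|\Theta(\xi)|\,(1+y^{-1/2})\,\frac{(1-\la)^{1/2}}{(1-\xi)^{3/2}}\,d\xi=C\epsilon_\Theta(z).\qed
$$

\section{Conditional variance and rigidity.}

\subsection{Subadditivity.}
In this subsection $\Prob$ is the determinantal process of an arbitrary projection $\Pi$ of finite rank $N$. For disjoint Borel sets $B$ and $F$ define
$$
v(B,F)=\E\Var\bigl(\#_B\,\big|\,X\setminus(B\cup F)\bigr).
$$
This is the least mean square error in predicting $\#_B$ when the particles in $F$ are hidden as well. It increases with $F$.

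\begin{proposition}\label{subadd}
1. If $F=F_1\cup\dots\cup F_n$, then $v(B,F)\le\sum_jv(B,F_j)$.

2. Let $\mu$ and $\mu_F$ be the conditional laws of $X\cap B$ given $X\setminus B$ and given $X\setminus(B\cup F)$, respectively. Then $\E\,d_B(\mu,\mu_F)\le\sqrt{2v(B,F)}$.
\end{proposition}

{\bf Proof.} We first recall the martingale property \cite{Ly,BQS}, which is elementary in finite rank. The density of $\Prob$ is $|\Psi|^2$, where $\Psi$ is a normalized Slater determinant. Suppose that $Y=X\setminus D$ has $N-l$ points. The function $\Psi(\cdot,Y)$ on $D^l$ is again a Slater determinant. So the conditional law of $X\cap D$ is determinantal, with the projection kernel
$$
\Pi^D(x,y)=\frac{l\int_{D^{l-1}}\Psi(x,Z,Y)\overline{\Psi(y,Z,Y)}\,dZ}{\int_{D^l}|\Psi(Z,Y)|^2\,dZ}.
$$
Integrating over $Y$ and summing over $l$ gives $\E\Pi^D=\chi_D\Pi\chi_D$. Applying this to a conditional process, we obtain
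\begin{equation}\label{mart}
\E\bigl(\Pi^{D'}\,\big|\,X\setminus D\bigr)=\chi_{D'}\Pi^D\chi_{D'},\qquad D'\subset D.
\end{equation}

The variance formula for a projection kernel reads
$$
v(B,F)=\E\|\chi_B\Pi^{B\cup F}\chi_F\|_{HS}^2.
$$
By monotonicity we may assume that the $F_j$ are disjoint. Then \eqref{mart} and Jensen's inequality give
$$
v(B,F)=\sum_j\E\|\chi_B\Pi^{B\cup F}\chi_{F_j}\|_{HS}^2\le\sum_j\E\|\chi_B\Pi^{B\cup F_j}\chi_{F_j}\|_{HS}^2.
$$
The last sum is $\sum_jv(B,F_j)$, which proves Claim 1.

Let $K=\Pi^B$, and let $K'$ be a conditionally independent copy of $K$ given $X\setminus(B\cup F)$. By \eqref{mart}, both have conditional mean $\bar K=\chi_B\Pi^{B\cup F}\chi_B$. Since $K$ is a projection,
$$
\E\|K-K'\|_{HS}^2=2\,\E\tr(\bar K-\bar K^2)=2v(B,F).
$$
The processes with kernels $K$ and $K'$ are at total variation distance at most $\|K-K'\|_{HS}$. Indeed, this is trivial if the ranks differ. Otherwise let $\alpha_i$ be the principal angles between the ranges. The scalar product of the two Slater determinants has modulus $\prod\cos\alpha_i$, so the distance is at most $(1-\prod\cos^2\alpha_i)^{1/2}\le(\sum\sin^2\alpha_i)^{1/2}\le\|K-K'\|_{HS}$. Since $\mu_F$ is the average over $K'$ of the process with kernel $K'$, Claim 2 follows. \qed

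\subsection{Hiding one arc.}
We return to $\Prob=\Prob_\Theta$, where $\Theta$ is a finite Blaschke product.

\begin{lemma}\label{arc}
Let $B\subset\T$ be compact, and let $t\in\T$ satisfy $\dist(t,B)\ge d$, where $0<d\le1$. Let $J=\{x\in\T:|x-t|<r\}$ with $r\le d/8$.

1. We have $v(B,J)\le C(d)\,r^{1/4}$.

2. If $\Theta$ satisfies \eqref{small} with $\la=1-r$, then $v(B,J)\le\omega(r)\,r^{1/4}$. Here $\omega$ depends only on $d,\kappa,M$, and $\omega(r)\to0$ as $r\to0$.
\end{lemma}

{\bf Proof.} Put $z=(1-r)t$ and $\ell=\log(d/4r)$. Let $g$ be the function $\varphi_z$ truncated from below at $\log2r$ and from above at $\log(d/2)$. Then $g=\log2r$ on $J$ and $g=\log2r+\ell$ on $B$. Truncation decreases the norm $\|\cdot\|_*$, so by \eqref{cov}
$$
\|g\|_*^2\le\|\varphi_z\|_*^2=\ell/2+O(1).
$$
In this proof, implied constants may depend on $d$.

The function $(g-\log2r)/\ell$ equals $1$ on $B$ and $0$ on $J$, and the total number of particles is fixed. Hence $\#_B-S_g/\ell$ is a function of $X\setminus(B\cup J)$. We predict $\#_B$ by the integer nearest to this quantity. An error of size at least $k$ forces $|S_g|\ge(k-\frac12)\ell$. By \eqref{subgauss}, $\Prob(|S_g|\ge a)\le2\exp(-a^2/2\|g\|_*^2)$. Therefore
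$$
v(B,J)\le\sum_{k\ge1}(2k-1)\,\Prob\bigl(|S_g|\ge(k-\tfrac12)\ell\bigr)\le\Prob(|S_g|\ge\ell/2)+O(r^{9/4}),
$$
and the first term on the right is $O(e^{-\ell/4})=O(r^{1/4})$. This proves Claim 1.

For Claim 2 we must show that $\Prob(\gamma S_g\ge\ell/2)=o(r^{1/4})$ for $\gamma=\pm1$. The difference $h=g-\varphi_z$ is the sum of two bounded functions. One is $r^{-1}$-Lipschitz and supported in an arc of length $O(r)$; the other is $2d^{-1}$-Lipschitz. So $\|h\|_*=O(1)$, and $\langle h,\varphi_z\rangle_*=O(1)$ by \eqref{cov}.

Let $\tilde\E$ be the expectation under the probability measure proportional to $e^{\gamma S_z}\Prob$, and put $Y=\gamma S_g-\ell/2$. Then
$$
\Prob(Y\ge0)=e^{-\ell/2}\,\E e^{\gamma S_z}\cdot\tilde\E\bigl(e^{\gamma S_h}e^{-Y}\chi_{Y\ge0}\bigr).
$$
By \eqref{subgauss}, the factor $e^{-\ell/2}\E e^{\gamma S_z}$ is $O(r^{1/4})$. By \eqref{subgauss} and Claim 2 of Lemma \ref{field}, the moments $\tilde\E e^{\pm2S_h}$ are bounded in terms of $d,\kappa,M$. The same claim gives, for each fixed real $p$ and small $r$,
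$$
\tilde\E\exp\Bigl(p\,\frac{\gamma S_z-\|\varphi_z\|_*^2}{\|\varphi_z\|_*}\Bigr)=\exp\Bigl(\frac{p^2}2+O_{\kappa,M}\Bigl(\frac{|p|}{\|\varphi_z\|_*}\Bigr)\Bigr).
$$
Consequently, along any sequence of data with $r\to0$ and fixed $d,\kappa,M$, the variable $Y/\|\varphi_z\|_*$ converges under the tilted measure to a standard Gaussian. So $e^{-Y}\chi_{Y\ge0}$, which is bounded by $1$, tends to $0$ in probability. The Cauchy--Schwarz inequality finishes the proof. \qed

\begin{proposition}\label{cover}
Let $\sigma$ and $B$ be disjoint compact subsets of $\T$. Let $(\Theta_N)$ be finite Blaschke products, and let $v_N$ be the function $v$ for $\Prob_{\Theta_N}$. Suppose that $\Haus^{1/4}(\sigma)=0$, or that $\Haus^{1/4}(\sigma)<\infty$ and $(\Theta_N)$ is thick on $\sigma$. Then for every $\eta>0$ there is an open set $F\supset\sigma$, disjoint from $B$ and contained in the $\eta$-neighbourhood of $\sigma$, such that $\limsup_Nv_N(B,F)\le\eta$.
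\end{proposition}

{\bf Proof.} Cover $\sigma$ by finitely many open arcs centred on $\sigma$, with arbitrarily small radii $r_j$, and let $F$ be their union. In the first case, $\sum r_j^{1/4}$ can be made arbitrarily small, and we apply Proposition \ref{subadd} and Claim 1 of Lemma \ref{arc}. In the second case, $\sum r_j^{1/4}$ can be kept bounded as $\max r_j\to0$. By Lemma \ref{thick}, Claim 2 of Lemma \ref{arc} applies to all these arcs once $N$ is large. \qed

\subsection{Proof of Claim 1 of Theorem \ref{model}.}
Take $\Theta_N$ from Lemma \ref{approx}, and let $B\subset U$ be compact. Proposition \ref{cover} gives compact sets $A_1\subset A_2\subset\cdots$, containing $B$ and exhausting $U$, such that
$$
\limsup_Nv_N(B,\T\setminus A_k)\le4^{-k}.
$$
Let $Z_{N,k}$ be the conditional expectation of $\#_B$ under $\Prob_{\Theta_N}$, given $X\cap(A_k\setminus B)$. By Lemma \ref{approx},
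$$
\limsup_N\int\min\bigl(1,(\#_B-Z_{N,k})^2\bigr)\,d\Prob_\Theta\le4^{-k}.
$$
So $\#_B$ is a limit in $\Prob_\Theta$-probability of functions of $X\setminus B$, and $\Prob_\Theta$ is rigid.

Now let $B=I$ be an arc, and let $\mathscr O$ be the set of all measures \eqref{ope} on $I$, with arbitrary $l$ and $\rho$. This set is closed in total variation. Indeed, along a convergent sequence $l$ is eventually constant, and along a subsequence the densities converge almost everywhere. Dividing the limit by the squared Vandermonde determinant, we get a symmetric function $G\ge0$ such that
$$
G(x,Y)\,G(x',Y')=G(x',Y)\,G(x,Y')
$$
for almost all $x,x'\in I$ and $Y,Y'\in I^{l-1}$. Thus $G$ factors in its first variable, and by symmetry it has the form $c\prod\rho(t_i)$.

Let $\mu_k$ be the conditional law of $X\cap I$ given $X\cap(A_k\setminus I)$. Under $\Prob_{\Theta_N}$, the conditional law of $X\cap I$ given $X\setminus I$ belongs to $\mathscr O$. By Claim 2 of Proposition \ref{subadd}, the bounds
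$$
\E\,d_I(\mu_k,\mathscr O)\le2^{1-k},\qquad\E\,d_I(\mu_k,\mu_{k+1})\le2^{2-k}
$$
hold under $\Prob_{\Theta_N}$ for large $N$. If two joint laws are at total variation distance $\delta$, their conditional laws are at mean distance at most $2\delta$. By Lemma \ref{approx}, the same two bounds therefore hold under $\Prob_\Theta$. So $\mu_k$ converges almost surely in total variation to an element of $\mathscr O$. By the martingale convergence theorem, the limit is $\Prob_\Theta(\cdot|X;U\setminus I)$. \qed

\section{Half charges and the absence of rigidity.}

\subsection{Two ways to create half a unit of charge.}
For a finite Blaschke product $\Theta$ and $z\in\D$, define probability measures
$$
\Q_z\propto\prod_{x\in X}|x-z|\cdot\Prob_\Theta,\qquad
\Q'_z\propto\prod_{x\in X}|x-z|^{-1}\cdot\Prob_{x\Theta}.
$$
The second has one more particle than the first. The next lemma shows that the extra particle lies near $z$.

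\begin{lemma}\label{half}
Let $z=\la t$, and let $\Theta$ satisfy \eqref{small}. For every Borel $A\subset\T$,
$$
d_A(\Q_z,\Q'_z)^{1/2}\le\|\chi_Ak_z\|+C(\kappa)\,\epsilon_\Theta(z).
$$
\end{lemma}

{\bf Proof.} Write $\beta=\beta_z$. We have $\Q_z=\Prob_V$ and $\Q'_z=\Prob_{V'}$, where
\begin{align*}
V&=(1-\bar zx)^{1/2}K_\Theta=H^2\cap\Theta\beta H^2_-,\\
V'&=(1-\bar zx)^{-1/2}K_{x\Theta}=H^2\cap x\Theta\beta^{-1}H^2_-.
\end{align*}
Here we used that powers of $1-\bar zx$ map $H^2$ onto itself, and powers of $1-z\bar x$ map $H^2_-$ onto itself. Let $b_z(x)=(x-z)/(1-\bar zx)$. Then $x\beta^{-1}=\beta b_z$ and $b_zH^2_-=H^2_-\oplus\mathbb Ck_z$. So $V\subset V'$, and $V'=V\oplus\mathbb C\psi$ for a unit vector $\psi$. By \eqref{coupling}, $d_A(\Q_z,\Q'_z)\le\|\chi_A\psi\|^2$.

The unit vector $\zeta=\Theta\beta k_z$ is orthogonal to $V$. We estimate its distance $\delta$ from $V'$. The orthogonal complement of $V'$ is the closure of $H^2_-+\Theta\beta b_zH^2$. The cosine of the angle between these two subspaces equals $\|\Gamma[x\Theta\beta^{-1}]\|$. This is at most $\kappa$, by Claim 1 of Lemma \ref{field} applied to $x\Theta$ with $u=-1$. So for $g_1\in H^2_-$ and $g_2\in\Theta\beta b_zH^2$ we have
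$$
\|g_1+g_2\|^2\ge(1-\kappa)\|g_1\|^2.
$$
Since $k_z\perp b_zH^2$, we have $\zeta\perp g_2$, and therefore
$$
|\langle\zeta,g_1+g_2\rangle|=|\langle\Gamma_1k_z,g_1\rangle|\le\|\Gamma_1k_z\|\,\|g_1\|.
$$
It follows that $\delta\le(1-\kappa)^{-1/2}\|\Gamma_1k_z\|$.

The projection of $\zeta$ onto $V'$ is a multiple of $\psi$. With a suitable phase of $\psi$ we thus have $\|\psi-\zeta\|\le\sqrt2\,\delta$. It remains to note that $|\zeta|=|k_z|$ on $\T$ and to apply Claim 3 of Lemma \ref{field}. \qed

\subsection{Uniform integrability.}
Let $E\subset\T$ be compact, with $\dim E>1/4$. By Frostman's lemma \cite[Chapter 8]{Ma}, there are $\delta\in(0,1)$ and a probability measure $\nu$ on $E$ such that
\begin{equation}\label{energy}
\iint|t-t'|^{-1/4-\delta}\,d\nu(t)\,d\nu(t')<\infty.
\end{equation}
Put $z_k(t)=(1-e^{-k})t$ for integers $k\ge0$.

\begin{lemma}\label{chaos}
Let $\Theta$ be a finite Blaschke product satisfying \eqref{small} for $\la=1-e^{-n}$ and all $t\in E$. Let $\gamma=\pm1$, and let $R_t=e^{\gamma S_{z_n(t)}}/\E e^{\gamma S_{z_n(t)}}$. Then, for every event $\mathscr A$ and every $L>0$,
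$$
\int\E(R_t\chi_{\mathscr A})\,d\nu(t)\le Ce^{-2\delta L}+Ce^{L/2}\,\Prob_\Theta(\mathscr A)^{1/2},
$$
where $C$ depends only on $\kappa,M,\delta,\nu$.
\end{lemma}

{\bf Proof.} Write $Y_k(t)=\gamma S_{z_k(t)}$. By \eqref{cov},
\begin{equation}\label{logcorr}
\langle\varphi_{z_j(t)},\varphi_{z_k(t')}\rangle_*=\tfrac12\min\Bigl(j,\,k,\,\log\frac2{|t-t'|}\Bigr)+O(1).
\end{equation}
Claim 2 of Lemma \ref{field} gives $\E e^{Y_n(t)}\ge ce^{n/4}$. This is the only lower bound we need; all upper bounds come from \eqref{subgauss} and \eqref{logcorr}.

Let $\mathscr G_t$ be the event that $Y_k(t)\le(\frac12+\delta)k+L$ for all $0\le k\le n$. We have $\E(R_te^{2\delta Y_k(t)})\le Ce^{(\delta+\delta^2)k}$. Markov's inequality gives
$$
\E(R_t\chi_{\mathscr G_t^c})\le C\sum_{k\ge0}e^{(\delta+\delta^2)k-2\delta((1/2+\delta)k+L)}=C\sum_{k\ge0}e^{-\delta^2k-2\delta L}\le C'e^{-2\delta L}.
$$

For $t,t'\in E$, let $k$ be the integer part of $\min(n,\log(2/|t-t'|))$. By \eqref{logcorr},
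$$
\|\varphi_{z_n(t)}+\varphi_{z_n(t')}-\varphi_{z_k(t)}\|_*^2=n-k/2+O(1).
$$
Since $\chi_{\mathscr G_t}\le\exp((\frac12+\delta)k+L-Y_k(t))$, we obtain
$$
\E(R_tR_{t'}\chi_{\mathscr G_t})\le Ce^{-n/2}\,e^{(1/2+\delta)k+L}\,e^{n/2-k/4}\le C'e^L|t-t'|^{-1/4-\delta}.
$$
By \eqref{energy}, the second moment of $\int R_t\chi_{\mathscr G_t}\,d\nu(t)$ is at most $Ce^L$. The Cauchy--Schwarz inequality completes the proof. \qed

\begin{proposition}\label{overlap}
Let $(\Theta_N)$ be thick on a compact set $E$ with $\dim E>1/4$. There is $\eta>0$ such that, for every compact $A\subset\T\setminus E$,
$$
\limsup_Nd_A(\Prob_{\Theta_N},\Prob_{x\Theta_N})\le1-\eta.
$$
\end{proposition}

{\bf Proof.} Take $\kappa,M$ from Lemma \ref{thick}; they also serve for $x\Theta_N$. Choose $L$, and then $\eta$, so that the bound in Lemma \ref{chaos} is at most $1/4$ for all events of probability less than $\eta$. For $\Theta=\Theta_N$ set
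$$
\Q=\int\Q_{z_n(t)}\,d\nu(t),\qquad\Q'=\int\Q'_{z_n(t)}\,d\nu(t).
$$
For fixed $n$, we have $\epsilon_{\Theta_N}(z_n(t))\to\epsilon_{\Theta_\infty}(z_n(t))$ uniformly in $t$. As $n\to\infty$, the latter quantity tends to $0$ for each $t\in E$, by Lemma \ref{thick} and dominated convergence. The norm $\|\chi_Ak_{z_n(t)}\|$ also tends to $0$, because $t\notin A$. By Lemma \ref{half}, we can therefore fix $n$ so that $d_A(\Q,\Q')\le1/4$ for all large $N$.

Suppose that $d_A(\Prob_{\Theta_N},\Prob_{x\Theta_N})>1-\eta$ for some large $N$. Then there is an event $\mathscr A$, depending only on $X\cap A$, with $\Prob_{\Theta_N}(\mathscr A)<\eta$ and $\Prob_{x\Theta_N}(\mathscr A^c)<\eta$. Lemma \ref{chaos} for $\Theta_N$ and $\gamma=1$ gives $\Q(\mathscr A)\le1/4$. The same lemma for $x\Theta_N$ and $\gamma=-1$ gives $\Q'(\mathscr A)\ge3/4$. This contradicts $d_A(\Q,\Q')\le1/4$. \qed

\subsection{Proof of Claim 2 of Theorem \ref{model}.}
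The function $M_\Theta$ is lower semicontinuous, so $\sigma_0(\Theta)$ is the union of the compact sets $\{M_\Theta\le j\}$, $j\in\mathbb N$. One of these sets has dimension greater than $1/4$, and the sequence of Lemma \ref{approx} is thick on it. Proposition \ref{overlap} gives $d_A(\Prob_\Theta,\Prob_{x\Theta})\le1-\eta$ for all compact $A\subset U$. Events depending on compact subsets of $U$ generate the Borel sigma-algebra, so $\Prob_\Theta$ and $\Prob_{x\Theta}$ are not mutually singular.

We have $K_{x\Theta_N}=K_{\Theta_N}\oplus\mathbb C\Theta_N$. By \eqref{coupling}, the process $\Prob_{x\Theta_N}$ is obtained from $\Prob_{\Theta_N}$ by adding one particle whose law is uniform on $\T$. These couplings are tight on $\Conf(U)\times U$. A limit point is a pair $(X,y)$ such that $X$ has law $\Prob_\Theta$, the point $y$ is uniform, and $X\cup\{y\}$ has law $\Prob_{x\Theta}$.

Let the compact arcs $I_j\subset U$ cover almost all of $U$. Suppose that there are Borel functions $n_j$ such that the event
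$$
\mathscr W=\{X:\ \#_{I_j}(X)=n_j(X\setminus I_j)\text{ for all }j\}
$$
has full $\Prob_\Theta$-measure. If $X\in\mathscr W$ and $y\in I_j$, then adding $y$ changes $\#_{I_j}$ without changing $X\setminus I_j$, so $X\cup\{y\}\notin\mathscr W$. Hence $\Prob_{x\Theta}(\mathscr W)=0$. The two measures would then be mutually singular, a contradiction. \qed

\section{Linear statistics and the proofs of Theorems \ref{main}, \ref{cue} and Corollary \ref{sets}.}

\subsection{Proof of Claim 3 of Theorem \ref{model}.}
The variance of $\sum f(x)$ equals
$$
\mathcal E(f)=\frac12\iint(f(x)-f(y))^2\,\frac{|\Theta(x)-\Theta(y)|^2}{|x-y|^2}\,dx\,dy.
$$
Let $P_z=|k_z|^2$ be the Poisson kernel. Put $f_z=f-f(z)$ and $V(z)=\int f_z^2P_z\,dx$. Expanding the squares and using $\int\Theta P_z\,dx=\Theta(z)$, we get
\begin{multline}\label{gap}
\iint(f(x)-f(y))^2\,|\Theta(x)-\Theta(y)|^2P_z(x)P_z(y)\,dx\,dy\\
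=4V(z)-4\operatorname{Re}\Bigl(\overline{\Theta(z)}\int f_z^2\Theta P_z\,dx\Bigr)+4\Bigl|\int f_z\Theta P_z\,dx\Bigr|^2\\
\ge4(1-|\Theta(z)|)\,V(z).
\end{multline}
Taking $z=0$ gives $V(0)\le C\mathcal E(f)$. Since $\int f^2dx=V(0)+f(0)^2$, it remains to bound $f(0)^2$.

Choose a set $E=\{M_\Theta\le j\}$ of positive dimension. By Frostman's lemma, it carries a probability measure $\nu$ that gives mass at most $Cr^\alpha$ to every arc of length $r$, for some $\alpha\in(0,1)$. By Lemma \ref{thick}, $|\Theta|\le\kappa<1$ on the radii ending in $E$. For $t\in E$ we have $f(\xi t)\to0$ as $\xi\to1$, because $f$ vanishes near $\sigma$. Also $|\nabla f(z)|\le CV(z)^{1/2}/(1-|z|)$. Integrating along radii and applying the Cauchy--Schwarz inequality, we find
\begin{equation}\label{radial}
f(0)^2\le C\int\int_0^1V(\xi t)\,(1-\xi)^{-1-\alpha/2}\,d\xi\,d\nu(t).
\end{equation}
One of $|x-z|$ and $|y-z|$ is at least $|x-y|/2$, so
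$$
P_z(x)P_z(y)\le C\,\frac{1-|z|}{|x-y|^2}\,\bigl(P_z(x)+P_z(y)\bigr).
$$
Moreover, $\int P_{\xi t}(x)\,d\nu(t)\le C(1-\xi)^{\alpha-1}$ uniformly in $x$. Substituting \eqref{gap} and these two bounds into \eqref{radial} gives
$$
f(0)^2\le C\mathcal E(f)\int_0^1(1-\xi)^{-1+\alpha/2}\,d\xi\le C'\mathcal E(f).\qed
$$

\subsection{Singular inner functions.}
Let $\tilde m$ be a finite measure on $\T$ whose support $\sigma$ has Lebesgue measure zero. The associated singular inner function satisfies $|\Theta(z)|=\exp(-\int P_z\,d\tilde m)$, and its singular set is $\sigma$. Suppose that, for some $s<1$, every arc of radius $r\le1$ centred on $\sigma$ has mass at least $cr^s$. Then
\begin{equation}\label{decay}
|\Theta(\xi t)|\le\exp\bigl(-c'(1-\xi)^{s-1}\bigr),\qquad t\in\sigma,
\end{equation}
so $M_\Theta$ is bounded on $\sigma$ and $\sigma_0(\Theta)=\sigma$.

{\bf Proof of Theorem \ref{main}.} The function $e^{2i\theta}$ is a singular inner function in the upper half-plane. The projection onto its model space has the kernel $e^{i\theta(x)}\Pi_m(x,y)e^{-i\theta(y)}$, which induces the process $\Prob_m$. The Cayley map $x\mapsto(x-i)/(x+i)$ carries this process to $\Prob_\Theta$, where $\Theta$ is a singular inner function in $\D$ whose measure is comparable to the image of $m$. In particular, \eqref{decay} holds. The Cayley map preserves the class \eqref{ope}, and it carries $dx/\pi(1+x^2)$ to the normalized Lebesgue measure.

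Regularity gives $0<\Haus^s(\sigma)<\infty$. For $s\le1/4$, we apply Claim 1 of Theorem \ref{model}. For $s>1/4$, we apply Claim 2 to a family of arcs avoiding the image of infinity. Claim 3 applies for every $s$. \qed

{\bf Proof of Corollary \ref{sets}.} The first assertion follows from Claim 1 of Theorem \ref{model}. For the second, take $s<1$ greater than the upper box dimension of $\sigma$. Let $\sigma_k$ be a maximal $2^{-k}$-separated subset of $\sigma$. The measure
$$
\tilde m=\sum_{k\ge0}2^{-ks}\sum_{t\in\sigma_k}\delta_t
$$
is finite, has support $\sigma$, and gives mass at least $cr^s$ to arcs of radius $r$ centred on $\sigma$. So \eqref{decay} holds, and Claim 2 of Theorem \ref{model} applies. \qed

\subsection{Proof of Theorem \ref{cue}.}
The eigenvalues of a Haar unitary matrix of size $N$ have law $\Prob_{x^N}$, and the sequence $(x^N)$ is thick on $\T$. The second assertion is thus a special case of Proposition \ref{overlap}.

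For the first assertion, fix $\eta>0$ and a compact set $B$, disjoint from $\sigma$, of measure at least $1-\eta$. Take $F$ from Proposition \ref{cover}. Let $Z$ be the integer nearest to the conditional expectation of $\#_B$ under $\Prob_{x^N}$, given $X\setminus(B\cup F)$. By Chebyshev's inequality, $\Prob_{x^N}(\#_B\ne Z)\le5\eta$ for large $N$.

In the coupling \eqref{coupling} of $\Prob_{x^N}$ and $\Prob_{x^{N+1}}$, the added particle is uniform. It falls in $B$ with probability at least $1-\eta$, and in that case it changes $\#_B$ without changing $Z$. Hence $\Prob_{x^{N+1}}(\#_B=Z)\le6\eta$. The event $\{\#_B=Z\}$ depends only on $X\setminus F$. Therefore $\liminf_Nd_N(\varepsilon)\ge1-11\eta$ as soon as $F$ contains the $\varepsilon$-neighbourhood of $\sigma$. \qed

\end{document}
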